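\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Center-stable manifold without spectral gap]{A center-stable manifold without spectral gap for the line soliton of the Zakharov--Kuznetsov equation}
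\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the flow of the Zakharov--Kuznetsov equation on the whole plane near the KdV line soliton. This wave is transversely unstable, and its unstable spectrum is a band which reaches the imaginary axis. For $H^1$ perturbations that decay exponentially ahead of the wave, with no weight in the transverse variable, we construct a Lipschitz center-stable manifold of infinite codimension. A solution stays close to the family of curved line solitons if and only if it starts on this manifold. In that case it converges locally to the original soliton, with no change of speed or phase.
\end{abstract}

\maketitle

\section{Introduction}

The Zakharov--Kuznetsov (ZK) equation
\begin{equation}\label{zk}
u_t+(\Delta u+u^2)_x=0,\qquad (x,y)\in\R^2,
\end{equation}
is a Hamiltonian model for ion-acoustic waves in a magnetized plasma \cite{ZK}. Its $y$-independent solutions solve the KdV equation. In particular it has the line soliton $Q(x-t)$, where
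\[
Q(x)=\tfrac32\sech^2(x/2),\qquad Q''-Q+Q^2=0 .
\]
All other speeds are obtained by scaling. In the frame of this wave, $u(t,x,y)=U(t,x-t,y)$, the equation reads
\begin{equation}\label{zktr}
U_t=\p_x(U-\Delta U-U^2).
\end{equation}
Linares, Pastor and Saut \cite{LPS} proved that \eqref{zktr} is globally well-posed in $Q+H^1(\R^2)$. That is, each datum gives a solution $U\in C(\R;Q+H^1)$, which depends continuously on the datum, uniformly on bounded time intervals. The flow conserves the energy-momentum functional
\[
\CS(Q+f)=\int_{\R^2}\tfrac12|\nabla f|^2+\tfrac12f^2-Qf^2-\tfrac13f^3 .
\]

Although $Q$ is asymptotically stable for KdV \cite{PW}, it is transversely unstable. There is a growing mode for every transverse frequency $0<|\eta|<\eta_*=\sqrt5/2$, and Rousset and Tzvetkov \cite{RT} proved nonlinear instability on $\R^2$. In simulations the wave breaks up into localized lumps \cite{KSS}.

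Much more is known for perturbations that are periodic in $y$. Yamazaki \cite{Y1} proved orbital and asymptotic stability when the period is at most $2\pi/\eta_*$, and Pelinovsky \cite{Pe} justified a normal form near this threshold. For longer periods Yamazaki \cite{Y2,Y3} constructed center-stable manifolds in the energy space. In all these results only finitely many modes are unstable, and a gap separates them from the rest of the spectrum. On the plane the growth rates fill an interval with endpoint $0$. This leaves two questions. Which localized perturbations of the line soliton escape the instability, and what becomes of them?

We answer both questions for small perturbations in the two-dimensional analogue of the space of Pego and Weinstein. Fix $a\in(0,\frac12)$ and set
\[
X=\{f\in H^1(\R^2): e^{ax}f\in H^1(\R^2)\}.
\]
We measure the distance to the family of curved line solitons by
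\[
d(U)=\inf_{\gamma\in H^1(\R)}\Big(\|U-Q(x-\gamma(y))\|_{H^1(\R^2)}+\|\gamma'\|_{L^2(\R)}\Big).
\]
In Section \ref{S:coord} we split $X=X^{cs}\oplus X^u$, where $X^{cs}$ consists of the data that excite no growing mode, and
\[
X^u=\big\{b(y)\sech^3(x/2): b\in L^2(\R),\ \operatorname{supp}\hat b\subset[-\eta_*,\eta_*]\big\}.
\]
There are $\varepsilon,\delta,C>0$ such that the following holds for $U(0)=Q+\xi+\phi$, where $\xi\in X^{cs}$ and $\phi\in X^u$ have norm less than $\varepsilon$.

\begin{enumerate}
\item {\it Existence of the center-stable manifold} ({\bf Theorem} \ref{T:main}).
\begin{itemize}
\item For each $\xi$ there is exactly one $\phi=h^{cs}(\xi)$ such that $d(U(t))\le\delta$ for all $t\ge0$.
\item The map $h^{cs}$ is Lipschitz, and its graph $\CW^{cs}$ is tangent to $X^{cs}$ at $Q$.
\end{itemize}
\item {\it Local dynamics near the line soliton.}
\begin{itemize}
\item On $\CW^{cs}$ we have $d(U(t))\le C\|\xi\|_X$ for all $t\ge0$. Every other solution leaves the region $d\le\delta$. ({\bf Proposition} \ref{P:char})
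\item On $\CW^{cs}$ we have $U=(Q+v)(t,x-\gamma(t,y),y)$ with
\[
\|e^{ax}v(t)\|_{H^1(\R^2)}+\|\nabla_{t,y}\gamma(t)\|_{L^2(\R)}+\|\gamma(t)\|_{L^\infty(\R)}\to0\quad\text{as }t\to+\infty .
\]
({\bf Proposition} \ref{P:asym})
\item An infinite-dimensional family of solutions converges locally to $Q$ in both time directions. ({\bf Corollary} \ref{C:homo})
\end{itemize}
\end{enumerate}

\begin{remark}
No weight in $y$ is imposed. Some decay as $x\to+\infty$ is needed already for the linearized flow, see Remark \ref{R:weight}. We do not study the regularity of $\CW^{cs}$ beyond Lipschitz continuity.
\end{remark}

We now explain the proof. The weight $e^{ax}$ damps the radiation, but it does not create a gap, because the growth rate vanishes linearly at $\eta=0$ and at $|\eta|=\eta_*$. The first point carries the phase $\gamma$, and the second carries the amplitude $A(t,y)$ of a nearly periodic ripple on the soliton. To leading order these behave like solutions of an elliptic system in the half-plane $t>0$, of the type
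\[
\Delta_{t,y}\gamma=\nabla(|A|^2)+O(|\nabla\gamma|^2),\qquad \bar\p A=O(|A||\nabla\gamma|+|A|^3).
\]
This system is scaling critical for $A(0)\in L^2$. It serves only as a guide, but it shows where the difficulty lies. The Lyapunov--Perron integrals have no exponential factor to make them converge, so one must first prove that a solution which merely stays close to $Q$ has to decay.

We prove this by induction on dyadic time scales. The balance law for the mass on each line $y=\text{const}$ bounds the long waves pointwise in frequency, and this limits the influence of distant times. The outcome is decay at the scale-invariant rate. Next we estimate the difference of two decaying solutions in $L^2$ in time. The Jordan block at $\eta=0$ would cost a logarithm here. The loss is removed by a quadratic normal form, together with a cancellation between the growing and the decaying long wave. Finally we solve a two-point problem on $[0,T]$ by continuation and let $T\to\infty$.

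Several tools come from earlier work. The weighted space is that of Pego and Weinstein \cite{PW}, and it was applied to ZK in \cite{Pe}. Imaginary eigenvalues are excluded with the virial identity of Martel \cite{Ma}, as in \cite{Y1}. Mizumachi \cite{Mi} used band-limited, $y$-dependent modulations for the stable line soliton of KP-II. As in Jin, Lin and Zeng \cite{JLZ}, the unstable coordinate is differentiable because translations fall only on smooth eigenfunctions, and the conserved functional $\CS$ gives the final bound in the energy space.

Center-stable manifolds of finite codimension are known for many dispersive equations, see for instance \cite{BJ,Sc,NS,JLZ}. Results without a spectral gap are rare. Duchon and Robert \cite{DR} found global decaying vortex sheets near the flat one. Recently Shao and Yang \cite{SY} treated the infinite capillary jet, and \cite{St1} treats Stokes waves. These two papers construct strong stable and unstable manifolds, formed by orbits which converge at a prescribed exponential rate, so the ends of the band are left out. A full description under localized perturbations is raised as a problem, for Stokes waves, in \cite{St2}. We know of no earlier center-stable manifold for a solitary wave whose unstable spectrum reaches the imaginary axis.

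Section \ref{S:coord} contains the spectral decomposition and the coordinates, and Section \ref{S:lin} the linear estimates. The manifold is constructed in Section \ref{S:constr}. Section \ref{S:dyn} describes the dynamics on it and off it.

\medskip
\noindent{\bf Notation.} We write $H^s_a=e^{-ax}H^s$, on $\R$ or $\R^2$, and $\|\cdot\|_s$ for the norm of $H^s_a(\R^2)$. The unweighted $L^2$ norm is $\|\cdot\|$. The pairing $\la f,g\ra=\int fg\,dx$ is bilinear and is taken in $x$ only. A hat denotes the Fourier transform in $y$, and $\nabla\gamma=(\gamma_t,\gamma_y)$. Constants, including a small $c>0$ that may decrease from line to line, never depend on $\delta$ or $T$ unless we say so.

\section{Coordinates near the line soliton}\label{S:coord}

\subsection{Linear decomposition}
Let $L=-\p_x^2+1-2Q$, $\mu_*=\eta_*^2=5/4$, and let $\psi$ be the positive multiple of $\sech^3(x/2)$ with $\|\psi\|=1$. It is classical that
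\[
L\psi=-\mu_*\psi,\qquad L\ge0\text{ on }\psi^\perp,\qquad \ker L=\operatorname{span}\{Q'\}.
\]
Moreover $\Lambda Q=Q+\frac x2Q'$ satisfies $L\Lambda Q=-Q$ and $\la\Lambda Q,Q\ra>0$. The linearization of \eqref{zktr} at $Q$ is $\CL=\p_x(L-\p_y^2)$. At frequency $\eta$ it acts as $\CL_\mu=\p_x(L+\mu)$, with $\mu=\eta^2$.

After conjugation by $e^{ax}$, the operator $e^{t\p_x(1+\mu-\p_x^2)}$ is a Fourier multiplier of modulus $e^{-at(1+\mu-a^2+3k^2)}$, where $k$ is the frequency in $x$. It gains one derivative at the cost of $t^{-1/2}$. By Duhamel's formula $\CL_\mu$ generates a semigroup on each $H^s_a(\R)$, and $e^{t\CL_\mu}$ is a compact perturbation of this multiplier, norm continuous in $\mu$. Hence the spectrum in $\re\lambda>-a/2$ consists of finitely many eigenvalues of finite multiplicity. They vary continuously with $\mu$, and they account for all the spectrum of $e^{t\CL_\mu}$ of modulus greater than $e^{-at/2}$. Eigenfunctions of $\CL_\mu$ lie in every $H^s_a$, and those of the transpose $-(L+\mu)\p_x$ lie in every $H^s_{-a}$. Expansions of eigenfunctions are understood in any of these norms.

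\begin{lemma}\label{L:spec}
The spectrum of $\CL_\mu$ on $L^2_a(\R)$ in $\re\lambda\ge0$ consists of a double eigenvalue $0$ if $\mu=0$, one simple positive eigenvalue if $0<\mu<\mu_*$, and a simple eigenvalue $0$ if $\mu=\mu_*$. It is empty if $\mu>\mu_*$.
\end{lemma}

\begin{proof}
Let $\CL_\mu f=i\nu f$ with $\nu\in\R$ and $0\ne f\in H^3_a$. Put $g=(L+\mu)f$, so that $g'=i\nu f$. If $\nu=0$ then $g=0$. Since $a<1$, $f$ then decays at both ends, so either $\mu=0$ and $f\in\mathbb CQ'$, or $\mu=\mu_*$ and $f\in\mathbb C\psi$.

Suppose $\nu\neq0$ and write $\nu=k(1+\mu+k^2)$ with $k\in\R$. The characteristic roots of the equation at infinity are $ik$ and $-ik/2\pm(1+\mu+3k^2/4)^{1/2}$. By Levinson's theorem, $f$ decays exponentially at $+\infty$, while $f=\alpha e^{ikx}+o(1)$ at $-\infty$, together with its derivatives. The quantity $|g|^2-2\nu\im(f\bar f')$ is constant in $x$. Its limits at $\pm\infty$ are $0$ and $|\alpha|^2(1+\mu+k^2)(1+\mu+3k^2)$. Hence $\alpha=0$, and $f$ decays exponentially at both ends. Now multiply $(L+\mu)g'=i\nu g$ by $\chi\bar g$, where $\chi=-Q'/Q$. Since $\chi'=Q/3$ and $\chi^2=1-2Q/3$, integration by parts gives
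\[
0=-\re\int\chi\bar g\,(L+\mu)g'=\frac12\int Q|g'+\chi g|^2+\frac\mu6\int Q|g|^2 .
\]
So $g=0$ if $\mu>0$. If $\mu=0$, then $g\in\mathbb CQ$ and $i\nu g=Lg'=0$. In both cases $f=0$, a contradiction. Thus eigenvalues can cross the imaginary axis only at $\lambda=0$, and only when $\mu\in\{0,\mu_*\}$.

At $\mu_*$ the kernel of the transpose is spanned by $\zeta_*=\int_{-\infty}^x\psi$, and $\la\psi,\zeta_*\ra>0$. So $0$ is a simple eigenvalue, and its derivative in $\mu$ is $\la\psi',\zeta_*\ra/\la\psi,\zeta_*\ra<0$ (compare \cite{Pe}). For large $\mu$ there is no spectrum in $\re\lambda\ge0$, because $\re(\CL_\mu f,f)_{L^2_a}\le(C-a\mu)\|f\|^2_{L^2_a}$. This proves the statement for $\mu>0$. The unstable eigenvalue is real because it is unique.

At $\mu=0$ the generalized kernel has the basis $e_1=-Q'$, $e_2=\Lambda Q$. Indeed $\CL_0e_2=e_1$, while $Q$ annihilates the range of $\CL_0$ but not $e_2$. The second vector of the dual basis is $Q/\la\Lambda Q,Q\ra$. We continue both bases analytically in $\mu$. On the continued subspace $\CL_\mu$ has the matrix
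\begin{equation}\label{jordan}
\begin{pmatrix}O(\mu)&1+O(\mu)\\ \sigma^2\mu+O(\mu^2)&O(\mu)\end{pmatrix},\qquad \sigma^2=\frac{\la -Q'',Q\ra}{\la\Lambda Q,Q\ra}>0 .
\end{equation}
Its eigenvalues are $\pm\sigma\sqrt\mu+O(\mu)$. The positive one is the unstable eigenvalue found above, so $\CL_0$ has no eigenvalue with $\re\lambda>0$.
\end{proof}

Fix a sufficiently small $\eta_0\in(0,\eta_*/10)$. Put $\kappa=\big||\eta|-\eta_*\big|$ and
\[
I_0=\{|\eta|\le\eta_0\},\qquad I_m=\{\eta_0<|\eta|<\eta_*-\eta_0\},\qquad I_*=\{\kappa\le\eta_0\}.
\]
Let $\lambda_+(\eta)$ be the unstable eigenvalue of $\CL_{\eta^2}$, continued to $I_0\cup I_m\cup I_*$. On $I_0$ let $\lambda_-(\eta)$ be the other eigenvalue of \eqref{jordan}. Let $\Pi_\eta$ be the Riesz projection for $\{\lambda_+,\lambda_-\}$ on $I_0$, the Riesz projection for $\lambda_+$ on $I_m\cup I_*$, and zero elsewhere.

\begin{lemma}\label{L:proj}
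There are real eigenfunctions $\zeta_\pm(\eta)$ of the transpose for $\lambda_\pm(\eta)$, even and continuous in $\eta$, with the following properties. We write $f_\pm=\la f,\zeta_\pm\ra$.
\begin{enumerate}
\item On $I_0$ we have $\pm\lambda_\pm\sim|\eta|$, $\zeta_\pm=Q+O(|\eta|)$ and $|\la Q',\zeta_+-\zeta_-\ra|\sim|\eta|$. For $\eta\ne0$,
\[
\Pi_\eta f=\alpha Q'+O(|f_+|+|f_-|)\quad\text{with}\quad|\eta\alpha|\lesssim|f_+|+|f_-| .
\]
\item On $I_m\cup I_*$ we have $\lambda_+\sim\eta_*-|\eta|$ and $\Pi_\eta f=f_+(c_\eta\psi+O(\kappa))$, with $c_\eta$ bounded.
\item For each $N$ there are $C,c>0$ such that $\|e^{t\CL_{\eta^2}}(1-\Pi_\eta)\|_{H^{-3}_a\to H^{-3}_a}\le Ce^{-ct}$ for $|\eta|\le N$.
\item $|\la\psi,\zeta_+\ra|\gtrsim1$ for $|\eta|\le\eta_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to $O(\eta^2)$, the right and left eigenvectors of \eqref{jordan} are $(1,\lambda_\pm)$ and $(\lambda_\pm,1)$, and their product is $2\lambda_\pm$. This gives (1). Part (2) follows from the transversal crossing at $\mu_*$. The spectral radius of $e^{\CL_{\eta^2}}(1-\Pi_\eta)$ is less than $1$, and this operator is piecewise norm continuous in $\eta$, with one-sided limits that have the same property. So (3) follows by compactness.

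For (4) it suffices to show that $\la\psi,\zeta_+\ra\ne0$. This is clear for $\mu=0$ and $\mu=\mu_*$. For $0<\mu<\mu_*$ we have $(L+\mu)\zeta_+'=-\lambda_+\zeta_+$. The characteristic equation $r^3-(1+\mu)r=\lambda_+$ has one root $r>1$ and two roots with negative real part. Hence $\zeta_+\in L^2_{-a}$ decays exponentially at both ends, and $\la(L+\mu)\zeta_+',\zeta_+'\ra=0$. If $\la\psi,\zeta_+\ra=0$, then $(\mu-\mu_*)\la\psi,\zeta_+'\ra=0$, and so $\la(L+\mu)\zeta_+',\zeta_+'\ra\ge\mu\|\zeta_+'\|^2>0$. This is a contradiction.
\end{proof}

We can now define a projection onto $X^u$ and its kernel:
\[
\widehat{\Pi^uf}=1_{|\eta|<\eta_*}\frac{\la\hat f,\zeta_+\ra}{\la\psi,\zeta_+\ra}\,\psi,\qquad X^{cs}=X\cap\ker\Pi^u .
\]
The map $\Pi^u$ is bounded from every $H^s_a(\R^2)$ to $X$. The space $X^u$ is a complement of $X^{cs}$, but it is not the unstable spectral subspace. The angle between that subspace and $X^{cs}$ is zero, because of the Jordan block at $\eta=0$.

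\subsection{Modulation}
Let $P$ and $P_*$ be the sharp Fourier projections onto $I_0$ and $I_*$. Let $\CB$ be the space of real functions in $PL^2(\R)$. On the ranges of $P$ and $P_*$ the $L^2$ norm controls all $H^k$ and $W^{k,\infty}$ norms, which we use without comment. For $\gamma\in\CB$ put $\tau_\gamma f=f(x-\gamma(y),y)$. The norm of $\tau_\gamma$ on $H^1$ is bounded in terms of $\|\gamma'\|$. On bounded subsets of $\CB$,
\begin{equation}\label{tau}
\|\tau_\gamma f\|_s\lesssim\|f\|_s,\qquad\|(\tau_{\gamma_1}-\tau_{\gamma_2})f\|_{s-1}\lesssim\|\gamma_1-\gamma_2\|\,\|f\|_s .
\end{equation}

\begin{lemma}\label{L:mod}
Every $U\in Q+X$ with $d(U)$ small has a representation
\begin{equation}\label{gauge}
U=\tau_\gamma(Q+v),\qquad\gamma\in\CB,\qquad P\la v,Q'\ra=0,\qquad\|v\|_{H^1}+\|\gamma'\|\sim d(U).
\end{equation}
It is unique among those with $\|v\|_{H^1}+\|\gamma'\|$ small. Locally in the topology of $H^1\cap L^2_a$, the map $U\mapsto\gamma$ is the restriction of a smooth map on an open subset of $Q+H_a^{-3}$.
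\end{lemma}

\begin{proof}
Let $\tilde\gamma$ be nearly optimal in the definition of $d(U)$, and put $\gamma_1=P\tilde\gamma$. Since $\|\tilde\gamma-\gamma_1\|_{H^1}\lesssim\|\tilde\gamma'\|$, we have $U=\tau_{\gamma_1}(Q+v_1)$ with $\|v_1\|_{H^1}+\|\gamma_1'\|\lesssim d(U)$. For $\gamma=\gamma_1+\beta$ the orthogonality condition reads $P\la Q+v_1,\tau_\beta Q'\ra=0$. The left side is smooth in $(\beta,v_1)\in\CB\times L^2$, and its $\beta$-derivative at $(0,0)$ is $\|Q'\|^2$ times the identity. So there is a locally unique solution, and $\|\beta\|\lesssim\|v_1\|$. This gives \eqref{gauge}.

If $\beta$ is the difference of two phases as in the statement, then $\|\beta'\|$ and $\int\min(1,\beta^2)\,dy\sim\|\tau_\beta Q-Q\|^2$ are small. Hence $\beta$ is small in $L^\infty$, then in $L^2$, and local uniqueness gives $\beta=0$. Finally, $P\la U,\tau_\gamma Q'\ra$ is smooth on $\CB\times(Q+H^{-3}_a)$. At \eqref{gauge} its $\gamma$-derivative is the invertible map $\beta\mapsto\|Q'\|^2\beta-P(\beta\la v,Q''\ra)$. The implicit function theorem gives the last claim.
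\end{proof}

\subsection{The ZK equation in these coordinates}
Let $U\in C([0,T];Q+X)$ solve \eqref{zktr} with $d(U(t))$ small. By Lemma \ref{L:mod}, $\gamma\in C^1([0,T];\CB)$. Substituting \eqref{gauge} we find
\begin{gather}
v_t=\CL v+\gamma_tQ'+\gamma_{yy}Q''+\p_xG,\label{veq}\\
G=\gamma_tv+\gamma_{yy}v_x+2\gamma_yv_{xy}-\gamma_y^2(Q+v)_{xx}-v^2 .\label{G}
\end{gather}
The orthogonality condition gives
\begin{equation}\label{gammat}
\|Q'\|^2\gamma_t=-P\la\CL v+\p_xG,Q'\ra .
\end{equation}
The function $V=v-\gamma Q'$ solves $V_t=\CL V+\p_xG$. Its modal coordinates $z_\pm=\la\hat V,\zeta_\pm\ra$ therefore satisfy
\begin{equation}\label{zeq}
\p_tz_\pm=\lambda_\pm z_\pm-\la\hat G,\zeta_\pm'\ra .
\end{equation}
For energy estimates we keep the third order terms in the linear part. With
\[
\CD^\gamma=\p_x\big(1+\gamma_t-\p_x^2-(\p_y-\gamma_y\p_x)^2\big),
\]
equation \eqref{veq} becomes
\begin{equation}\label{veq2}
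v_t=\CD^\gamma v-\p_x(2Qv+v^2)+\gamma_tQ'+\gamma_{yy}Q''-\gamma_y^2Q''' .
\end{equation}

We also need the balance law $\p_t\int\frac12U^2dx=\p_y\int U_xU_y\,dx$, which holds in the sense of distributions by mollifying \eqref{zktr}. We write it in terms of $v$ and subtract the pairing of \eqref{veq} with $Q$. The linear terms cancel and leave
\begin{equation}\label{mass}
\la G,Q'\ra=\p_tq_0-\p_yq_1,\qquad q_0=\frac12\int v^2dx,\quad q_1=\int v_xv_y-\gamma_y(2Q'v_x+v_x^2)\,dx .
\end{equation}

\section{Linear analysis}\label{S:lin}

In the weighted spaces $\CD^\gamma$ behaves like a parabolic operator.

\begin{lemma}\label{L:energy}
Let $\gamma\in C^1([0,T];\CB)$ with $\sup_t\|\nabla\gamma\|$ small, and let $s\in\{0,1\}$. If $f\in L^2_tH^{s+1}_a$ solves $f_t=\CD^\gamma f+F$ with $F\in L^2_tH_a^{s-1}$, then
\[
\tfrac d{dt}\|f\|_s^2+c\|f\|_{s+1}^2\lesssim\|F\|_{s-1}^2 .
\]
\end{lemma}

\begin{proof}
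After conjugation by $e^{ax}$, the symbol of $\CD^0$ has real part $-a(1-a^2+3k^2+\eta^2)$. The difference $\CD^\gamma-\CD^0$ is a third order differential operator with real coefficients, which are $O(\|\nabla\gamma\|)$ together with their spatial derivatives. Its symmetric part has order two. So it contributes $O(\|\nabla\gamma\|\,\|f\|_{s+1}^2)$, which is absorbed. The computation is justified by Friedrichs' mollifiers, whose commutators with $\CD^\gamma$ tend to zero strongly as maps from $H^{s+1}_a$ to $H_a^{s-1}$.
\end{proof}

\begin{lemma}\label{L:cauchy}
Let $U=Q+f$ solve \eqref{zktr} with $f(0)\in X$, and let $T<\infty$.
\begin{enumerate}
\item $f\in C([0,T];X)\cap L^2(0,T;H^2_a)$, and $f$ is the only weak solution in $L^\infty(0,T;X)$ with this datum.
\item The map $f(0)\mapsto f$ is continuous from $X$ to $C([0,T];H^1\cap L^2_a)$. The map $f(0)\mapsto f(T)$ is $C^1$ from $X$ to $L^2_a$.
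\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varphi=e^{2ax}/(1+e^{2ax}/n)$, so that $|\varphi''|+|\varphi'''|\lesssim\varphi'\lesssim\varphi$ uniformly in $n$. We have
\[
\frac d{dt}\int\varphi f^2+\int\varphi'(f^2+3f_x^2+f_y^2)=\int(\varphi'''+2\varphi'Q-2\varphi Q')f^2+\frac43\int\varphi'f^3 .
\]
The last term is at most $C\|f\|\,\|\sqrt{\varphi'}f\|\,\|\sqrt{\varphi'}f\|_{H^1}$. Gronwall's inequality and the limit $n\to\infty$ give $f\in L^\infty_tL^2_a\cap L^2_tH^1_a$.

Now consider the linear equation $g_t=\CD^0g-\p_x((2Q+p)g)$ with $p\in L^\infty_tH^1$. For $s=0,1$ we have $\|pg\|_s\lesssim\|p\|_{H^1}\|g\|_{s+1/2}$. By Lemma \ref{L:energy} the equation is well-posed in $C_tH^s_a\cap L^2_tH^{s+1}_a$, and its propagator is a locally Lipschitz function of $p$ in operator norm. Taking $g=p=f$ gives the regularity in (1). The difference of two solutions solves the same equation with $p=f_1+f_2$. This gives uniqueness. Since $p$ depends continuously on the data by \cite{LPS}, it also gives (2).
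\end{proof}

We use Schur's test in the following form. A kernel $\mathcal K(t,s)\ge0$ that is homogeneous of degree $-1$ defines a bounded operator on $L^2(0,\infty)$ if $\int_0^\infty\mathcal K(1,s)s^{-1/2}ds<\infty$.

\begin{lemma}\label{L:edge}
For $0\le t\le T$ and $0<\kappa<1$ let
\[
F(t,\kappa)=\big(e^{-c\kappa t}+e^{-c\kappa(T-t)}\big)|z(\kappa)|+\int_0^Te^{-c\kappa|t-s|}|\rho(s)|\,ds .
\]
Then, uniformly in $T$,
\[
\|F\|_{L^\infty_tL^2_\kappa}+\|\kappa F\|_{L^2_tL^2_\kappa}+\|t^{-1/4}F\|_{L^2_tL^{4/3}_\kappa}\lesssim\|z\|_{L^2_\kappa}+\|\rho\|_{L^2_t}.
\]
\end{lemma}

\begin{proof}
Consider first the integral term. The first bound is Schur's test for $(t+s)^{-1}$. The second is Young's inequality in $t$. The third is Schur's test for $t^{-1/4}|t-s|^{-3/4}$.

For the terms with $z$, only the third bound needs a proof. Let $\beta(t)=\|e^{-c\kappa t}z\|_{L^{4/3}}$. H\"older's inequality gives $\beta(t)\lesssim t^{-1/8}\|\kappa^{1/8}e^{-c\kappa t/2}z\|_{L^2}$, so $\int_0^\infty t^{-1/2}\beta^2dt\lesssim\|z\|^2$ by Fubini's theorem. Since $\beta$ is decreasing, $\int_0^Tt^{-1/2}\beta(T-t)^2dt\le\int_0^Tt^{-1/2}\beta(t)^2dt$.
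\end{proof}

\section{Construction of the center-stable manifold}\label{S:constr}

\subsection{Outline of the construction}
Let $1\le T\le\infty$, where $[0,\infty]$ is to be read as $[0,\infty)$. A solution $U$ of \eqref{zktr} is a \emph{$\delta$-orbit} on $[0,T]$ if
\[
\|U(0)-Q\|_X\le\delta\quad\text{and}\quad d(U(t))\le\delta\ \text{ on }[0,T].
\]
It is \emph{admissible} if $T=\infty$, or if $T<\infty$ and $\Pi^uV(T)=0$. The last condition means that $z_+(T,\eta)=0$ for $|\eta|<\eta_*$. The estimates below hold for all sufficiently small $\delta$.

We first show that admissible orbits decay (Proposition \ref{P:decay}). We then show that they depend in a Lipschitz way on the $X^{cs}$ component of the data, uniformly in $T$ (Proposition \ref{P:diff}). This bound is used to construct them for finite $T$, and we conclude by passing to the limit.

\subsection{A priori estimates}

\begin{lemma}\label{L:bound}
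Along a $\delta$-orbit, $\|v(t)\|_X+\|\nabla\gamma(t)\|\lesssim\delta$, and $\int_J\|v\|_2^2\,dt\lesssim\delta^2$ on each unit interval $J\subset[0,T]$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:mod} and \eqref{tau} we have $\|v\|_{H^1}+\|\gamma_y\|\lesssim\delta$ and $\|\gamma(0)\|+\|v(0)\|_1\lesssim\delta$. From \eqref{gammat} we get $\|\gamma_t\|\lesssim\delta+\delta\|\gamma_t\|$, so $\|\gamma_t\|\lesssim\delta$. Since $\|v^2\|_1\lesssim\delta\|v\|_2$, Lemma \ref{L:energy} applied to \eqref{veq2} gives
\begin{equation}\label{H1a}
\tfrac d{dt}\|v\|_1^2+c\|v\|_2^2\lesssim\|Qv\|_1^2+\|\nabla\gamma\|^2 .
\end{equation}
The right side is $O(\delta^2)$, because $\|Qv\|_1\lesssim\|v\|_{H^1}$.
\end{proof}

From now on $U_1$ and $U_2$ are two $\delta$-orbits on $[0,T]$. We separate the slowly decaying ripple from the rest:
\[
v_j=A_j\psi+w_j,\qquad A_j=P_*\la v_j,\psi\ra .
\]
With $K=\p_y^2+\eta_*^2$ we have $\CL(A_j\psi)=-(KA_j)\psi'$. The letters $v,w,A,\gamma,V,z_\pm,G$ without an index $j$ denote differences, such as $v=v_1-v_2$. We measure them by
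\begin{gather*}
W(t)=\|w\|_0+\|\nabla\gamma\|+\|KA\|,\qquad B(t)=\|\hat A\|_{L^{4/3}},\\
Z(t)=\|z_-\|_{L^2(I_0)}+\|z_+\|_{L^2(I_0\cup I_m)}+\|\kappa z_+\|_{L^2(I_*)},
\end{gather*}
and we put $d_0(\eta)=\|\hat V(0,\cdot,\eta)\|_{L^2_a}$ and $D=\|V(0)\|_0$. Let $W_j,B_j$ denote $W,B$ for the pair $(U_j,Q)$. They are $O(\delta)$ by Lemma \ref{L:bound}. The nonlinear terms will be bounded by
\begin{gather*}
\rho=\delta W+W_2\|A\|,\qquad S=(B_1+B_2)B,\qquad\theta=\|\gamma_y\|\,\|v_2\|_2,\\
\omega=W_1+W_2+B_1^2+B_2^2 .
\end{gather*}
A single orbit corresponds to $U_2=Q$. In that case $\rho=\delta W$, $S=B^2$, $\theta=0$ and $\omega=W+B^2$. Since $\la Q',\zeta_\pm\ra=O(|\eta|)$ on $I_0$, we always have
\begin{equation}\label{zW}
\|z_-\|_{L^2(I_0)}+\|z_+\|_{L^2(I_0\cup I_m)}\lesssim W,\qquad\|z_+\|_{L^2(I_*)}\lesssim\|v\|_0 .
\end{equation}
Finally, let $q$ be the Fourier transform of $\frac12(A_1^2-A_2^2)$. It vanishes on $I_*$, and Young's inequality gives $\|q\|\lesssim S$.

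\begin{lemma}\label{L:nonlin}
\begin{enumerate}
\item For each fixed $N$ and $|\eta|\le N$, we have $\|\hat G(\eta)\|_{H^{-2}_a}\lesssim\rho+|q(\eta)|$.
\item On $I_0$ the functions $\tilde z_\pm=z_\pm+q$ satisfy
\begin{equation}\label{nf}
\p_t\tilde z_\pm=\lambda_\pm\tilde z_\pm+m+|\eta|k_\pm,\qquad|m|\lesssim\omega(W+\rho+S),\quad|k_\pm|\lesssim\rho+|q|,
\end{equation}
with the same $m$ for both signs.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $G_j=-A_j^2\psi^2+G_j^\flat$. Call $w_j$ and $\nabla\gamma_j$, and their derivatives, \emph{good} factors. Each term of $G_j^\flat$ is a good factor times either another good factor or a derivative of $A_j\psi$, possibly with a further factor $\p_y\gamma_j$ or $Q''$. The derivatives on $w_j$ can be moved outside the product, since $\gamma_j$ is band-limited and does not depend on $x$. We estimate the products in $L^1_y$ by the Cauchy--Schwarz inequality. For $w_1^2-w_2^2$ we use $\|e^{ax}ww_j\|_{L^1(\R^2)}\le\|w\|_0\|w_j\|$ and $L^1(\R)\subset H^{-2}(\R)$. In $G_1^\flat-G_2^\flat$ the difference falls either on the first good factor, which gives $\delta W$, or on a later factor, which gives $W_2(\|A\|+W)$. Both are $O(\rho)$.

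(2) By (1) and Lemma \ref{L:proj}, the source in \eqref{zeq} is $-\la\hat G,Q'\ra+O(|\eta|(\rho+|q|))$. The product of $A_j$ with one or two factors $\nabla\gamma_j$ has no frequencies in $I_0$. Also $\la\psi^2,Q'\ra=0$ by parity. So, at frequencies in $I_0$,
\[
-\la G_j,Q'\ra=A_jp_j+(\text{terms with two good factors}),\qquad p_j=2\la w_j,\psi Q'\ra .
\]
As $|Q'|\lesssim e^{2ax}$, the terms with two good factors contribute $O((W_1+W_2)W)$ to the Fourier transform of the difference. We put them in $m$.

Differentiating $(L+\mu_*)\psi=0$ gives $(L+\mu_*)\psi'=2Q'\psi$. Hence \eqref{veq} yields
\begin{equation}\label{At}
\p_tA_j=-P_*p_j+KP_*\la w_j,\psi'\ra-P_*\la G_j^\flat,\psi'\ra .
\end{equation}
Put $n_j=P_*\la w_j,\psi'\ra+K^{-1}(1-P_*)p_j$. This is a bounded linear function of $w_j\in L^2_a$ with values in $H^2(\R)$. By \eqref{At}, $p_j=-\p_tA_j+Kn_j-P_*\la G^\flat_j,\psi'\ra$, and therefore
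\[
A_jp_j=-\tfrac12\p_tA_j^2+\p_y(A_j\p_yn_j-n_j\p_yA_j)+n_jKA_j-A_jP_*\la G_j^\flat,\psi'\ra .
\]
We take the difference and the Fourier transform. The first term gives $-\p_tq$. The second is $O(|\eta|\rho)$, and the third is $O((W_1+W_2)W)$. The last term contains either two factors $A_j$ and a good factor, or one factor $A_j$ and two good factors. In the first case we use $L^{4/3}*L^2\subset L^4$ and $L^{4/3}*L^4\subset L^\infty$, and we obtain $O(B_1^2W+W_2S+\omega W)$. In the second case we obtain $O(\delta(W_1+W_2)W+W_2^2\|A\|)$. So the third and fourth terms can be put in $m$. Since $\lambda_\pm q=O(|\eta||q|)$, this proves \eqref{nf}.
\end{proof}

The next lemma says that the modal coordinates control the whole solution.

\begin{lemma}\label{L:slave}
Let $Y=Z+\rho+S+\theta$ and $\CE[Y](t)=\big(\int_0^te^{-c(t-s)}Y(s)^2ds\big)^{1/2}$. Then
\begin{equation}\label{slave}
\|w(t)\|_0\lesssim e^{-ct}D+\CE[Y](t),\qquad W(t)\lesssim e^{-ct}D+Y(t)+\CE[Y](t),
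\end{equation}
and for $\eta\in I_*$,
\begin{equation}\label{Ahat}
|\hat A(t,\eta)|\lesssim|z_+(t,\eta)|+e^{-ct}d_0(\eta)+\int_0^te^{-c(t-s)}\rho(s)\,ds .
\end{equation}
\end{lemma}

\begin{proof}
Let $N\ge2\eta_*$ be a constant to be fixed below. For $|\eta|\le N$ put $r(t,\eta)=\|(1-\Pi_\eta)\hat V\|_{H_a^{-3}}$. Lemmas \ref{L:proj}(3) and \ref{L:nonlin}(1) give
\begin{equation}\label{r}
r(t,\eta)\lesssim e^{-ct}d_0(\eta)+\int_0^te^{-c(t-s)}(\rho+|q|)\,ds .
\end{equation}
On $I_*$ we have $\hat v=\hat V=z_+(c_\eta\psi+O(\kappa))+O(r)$. Hence $|\hat A|\lesssim|z_+|+r$, which proves \eqref{Ahat}, and $\hat w=O(\kappa|z_+|+r)$. On $I_0$ we have
\[
\hat w=\hat v=(\alpha+\hat\gamma)Q'+O(|z_+|+|z_-|+r),\qquad|\eta\alpha|\lesssim|z_+|+|z_-| .
\]
Since $\la\hat v,Q'\ra=0$ there, $\alpha+\hat\gamma$, $\hat w$ and $\eta\hat\gamma$ are all $O(|z_+|+|z_-|+r)$. At the other frequencies $\hat w=\hat V$. Using also \eqref{gammat} and \eqref{At}, we conclude that
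\begin{equation}\label{weak}
\|\hat w\|_{L^2(|\eta|\le N;H^{-3}_a)}+\|\nabla\gamma\|+\|KA\|+\|A_t\|\lesssim Z+\|r\|+\rho+S .
\end{equation}

It remains to recover the lost derivatives. By \eqref{veq2}, $\p_tw_j=\CD^{\gamma_j}w_j+F_j$, where
\begin{align*}
F_j={}&-\p_x(2Qw_j+v_j^2)+(\CD^{\gamma_j}-\CD^0)(A_j\psi)-(\p_tA_j)\psi-(KA_j)\psi'\\
&+(\p_t\gamma_j)Q'+(\p_y^2\gamma_j)Q''-(\p_y\gamma_j)^2Q''' .
\end{align*}
Thus $w_t=\CD^{\gamma_1}w+F$ with $F=F_1-F_2+(\CD^{\gamma_1}-\CD^{\gamma_2})w_2$. The last term has $H^{-1}_a$ norm $O(\delta W+\theta)$. Also $\|v_1^2-v_2^2\|_0\lesssim\delta\|w\|_1+\rho+S$. So, with a constant independent of $N$,
\[
\|F\|_{-1}\lesssim\|w\|_0+\delta\|w\|_1+\|\nabla\gamma\|+\|KA\|+\|A_t\|+\rho+S+\theta .
\]
We have $\|w\|_0\le N^{-1}\|w\|_1+C_N\|\hat w\|_{L^2(|\eta|\le N;H_a^{-3})}$. Fix $N$ large, and then take $\delta$ small. Lemma \ref{L:energy} and \eqref{weak} give
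\[
\tfrac d{dt}\|w\|_0^2+c\|w\|_1^2\lesssim Y^2+\|r\|^2 .
\]
By \eqref{r}, $\|r\|\lesssim e^{-ct}D+\CE[Y]$. This proves the first inequality in \eqref{slave}, and the second follows from \eqref{weak}.
\end{proof}

\begin{proposition}\label{P:decay}
There is $C_0$ such that every admissible $\delta$-orbit $U_j$ satisfies
\begin{equation}\label{decay}
W_j(t)\le C_0\delta(1+t)^{-1/2},\qquad B_j(t)\le C_0\delta(1+t)^{-1/4}\qquad\text{on }[0,T].
\end{equation}
\end{proposition}

\begin{proof}
We work with the pair $(U_j,Q)$ and drop the index. Note that $W,B,Y,D\lesssim\delta$.

{\it Step 1: a pointwise bound for long waves.} In \eqref{mass} we have $\|q_0\|_{L^1}+\|q_1\|_{L^1}\lesssim\delta^2$. On $I_0$, Lemma \ref{L:nonlin}(1) gives $\|\hat G\|_{H^{-2}_a}\lesssim\delta^2$, so \eqref{zeq} becomes
\[
\p_t(z_\pm+\hat q_0)=\lambda_\pm(z_\pm+\hat q_0)+O(\delta^2|\eta|).
\]
Hence $|z_+(t)|\le e^{-\lambda_+(t'-t)}|z_+(t')|+C\delta^2$ for $t'\ge t$. If $T<\infty$ we take $t'=T$. If $T=\infty$, then \eqref{zW} and Fatou's lemma give
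\begin{equation}\label{fatou}
\liminf_{t'\to\infty}|z_+(t',\eta)|<\infty\quad\text{for a.e. }|\eta|<\eta_* ,
\end{equation}
and we let $t'\to\infty$. In both cases $|z_+|\lesssim\delta^2$. Moreover
\begin{equation}\label{dirichlet}
z_-(0)=z_+(0)+O(|\eta|d_0),
\end{equation}
because $\zeta_+-\zeta_-=O(|\eta|)$. Integrating the equation for $z_-$ forward, we obtain
\begin{equation}\label{low}
|z_\pm(t,\eta)|\lesssim\delta^2+|\eta|d_0(\eta)\qquad\text{on }[0,T]\times I_0 .
\end{equation}

{\it Step 2: induction on the time scale.} Let $M\ge1$ satisfy $M^2\delta\le1$. Suppose that for some $R\ge1$,
\begin{equation}\label{IH}
W\le M\delta R^{-1/2}\quad\text{on }[R,T].
\end{equation}
We claim that, with $C$ independent of $M$ and $R$,
\begin{equation}\label{claim}
W\le C\delta R^{-1/2},\qquad B\le C\delta R^{-1/4}\quad\text{on }[4R,T].
\end{equation}
This implies the proposition. Indeed, choose $M\ge2C$ so large that \eqref{IH} holds for $R=1$, and then take $\delta\le M^{-2}$. By \eqref{claim}, \eqref{IH} passes from $R$ to $4R$, so \eqref{claim} holds for all $R=4^n$.

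Fix $t_1\in[4R,T]$ and put $J_l=[t_1-lR,\min(t_1+lR,T)]$ for $l=1,2,3$. On $J_3$ we have $\rho\le\delta R^{-1/2}$. To estimate a mode on $J_l$, we integrate from the left end of $J_{l+1}$ if its eigenvalue is negative, and from the right end if it is positive. That endpoint is at distance at least $R$ from $J_l$, unless it is $T$. In the latter case $z_+$ vanishes there.

On $I_*$ the source in \eqref{zeq} is $O(\rho)$. With \eqref{Ahat} we get, for $t\in J_2$,
\[
|z_+|+|\hat A|\lesssim b(\eta):=1_{I_*}\Big(e^{-c\kappa R}d_1(\eta)+\delta R^{-1/2}\min(R,\kappa^{-1})\Big).
\]
Here $d_1$ is the sum of $d_0$ and the values of $|z_+|$ at the ends of $J_3$, so $\|d_1\|_{L^2(I_*)}\lesssim\delta$. It follows that $\|b\|_{L^{4/3}}\lesssim\delta R^{-1/4}$ and $\|\kappa b\|\lesssim\delta R^{-1/2}$. This proves the bound for $B$. It also shows that on $J_2$
\[
|q|\lesssim b*b,\qquad S+\|b*b\|\lesssim\delta^2R^{-1/2},\qquad|m|\lesssim M^2\delta^2R^{-1}\le\delta R^{-1}.
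\]

Now let $t\in J_1$. On $I_m$ we have $\lambda_+\ge c$, so $\|z_+\|_{L^2(I_m)}\lesssim\delta e^{-cR}+\sup_{J_2}(\rho+S)$. On $I_0$ we integrate \eqref{nf} and bound the endpoint values by \eqref{low}:
\[
|z_\pm|\lesssim e^{-c|\eta|R}(\delta^2+|\eta|d_0)+\delta R^{-1}\min(R,|\eta|^{-1})+\delta R^{-1/2}+b*b .
\]
Each term has $L^2(I_0)$ norm $O(\delta R^{-1/2})$. Altogether $Y\lesssim\delta R^{-1/2}$ on $J_1$. Since $Y\lesssim\delta$ at earlier times, \eqref{slave} gives $W(t_1)\lesssim\delta e^{-cR}+\delta R^{-1/2}$. This proves \eqref{claim}.
\end{proof}

\begin{proposition}\label{P:diff}
Let $T<\infty$, and let $U_1,U_2$ be $\delta$-orbits on $[0,T]$ that satisfy \eqref{decay}. Write $U_1(0)-U_2(0)=\xi+\phi\in X^{cs}\oplus X^u$, and set
\begin{align*}
\CN&=\|W\|_{L^2(0,T)}+\|t^{-1/4}B\|_{L^2(0,T)}+\sup_{[0,T]}\big(\|A\|+\|w\|_0+\|\gamma_y\|\big),\\
\Theta&=T^{1/2}\|z_+(T)\|_{L^2(I_0)}+\|z_+(T)\|_{L^2(|\eta|<\eta_*)} .
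\end{align*}
Then
\begin{equation}\label{diff}
\CN\lesssim\|\xi\|_0+\Theta,\qquad\|\phi\|_X\lesssim\delta\|\xi\|_0+\Theta .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\|W_2\|_{L^2_t}\lesssim\delta$. Indeed, this is trivial when $U_2=Q$. Once that case is proved, we apply it to the pair $(U_2,Q)$, for which $\Theta\lesssim\delta$ by \eqref{zW} and \eqref{decay}.

{\it Step 1: the sources.} Cover $[0,T]$ by unit intervals $J\subset[0,T]$ with bounded overlap. As $\|\gamma_{ty}\|\lesssim\|\gamma_t\|$, we have
\begin{equation}\label{gsup}
\sum_J\sup_J\|\gamma_y\|^2\lesssim\|W\|_{L^2_t}^2 .
\end{equation}
With Lemma \ref{L:bound} this gives $\|\theta\|_{L^2_t}\lesssim\delta\CN$. By \eqref{decay}, $S\lesssim\delta t^{-1/4}B$ and $\omega\lesssim\delta(1+t)^{-1/2}$. Writing $\bar m(t)=\|m(t)\|_{L^\infty(I_0)}$, we obtain
\begin{equation}\label{sources}
\|\rho+S+\theta\|_{L^2_t}+\|(1+t)^{1/2}\bar m\|_{L^2_t}+\|k_\pm\|_{L^2_tL^2(I_0)}\lesssim\delta\CN .
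\end{equation}
In the next two steps we prove
\begin{gather}
\|Z\|_{L^2_t}+\|t^{-1/4}B\|_{L^2_t}+\sup_t\|A\|\lesssim D+\Theta+\delta\CN,\label{goal1}\\
\|z_+(0)\|_{L^2(|\eta|<\eta_*)}\lesssim\Theta+\delta\CN .\label{goal2}
\end{gather}

{\it Step 2: the frequencies $I_m\cup I_*$.} We integrate \eqref{zeq} backward from $T$ if $|\eta|<\eta_*$, and forward from $0$ otherwise. On $I_m$ both bounds follow from Young's inequality. On $I_*$ the source is $O(\rho)$, and they follow from Lemma \ref{L:edge} and \eqref{Ahat}.

{\it Step 3: the frequencies $I_0$.} We integrate \eqref{nf} for $\tilde z_+$ backward from $T$. We then insert $\tilde z_-(0)=\tilde z_+(0)+O(|\eta|d_0)$, which is \eqref{dirichlet}, and integrate $\tilde z_-$ forward. The result is
\begin{equation}\label{green}
\begin{split}
\tilde z_\pm(t)=\int_0^T\Gamma_\pm(t,s)\,m(s)\,ds+O\Big(&|\eta|e^{-c|\eta|t}d_0+e^{-c|\eta|(T-t)}|\tilde z_+(T)|\\
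&+\int_0^T|\eta|e^{-c|\eta||t-s|}(|k_+|+|k_-|)\,ds\Big),
\end{split}
\end{equation}
where
\[
\Gamma_+=-1_{s>t}e^{\lambda_+(t-s)},\qquad\Gamma_-=1_{s<t}e^{\lambda_-(t-s)}-e^{\lambda_-t-\lambda_+s}.
\]
The difference of these kernels contains the factor $1-e^{(\lambda_--\lambda_+)\min(s,t)}$. Hence
\begin{equation}\label{cancel}
|\Gamma_\pm|\lesssim e^{-c|\eta||t-s|},\qquad|\Gamma_+-\Gamma_-|\lesssim\min(1,|\eta|s)\,e^{-c|\eta||t-s|}.
\end{equation}
Since $\Gamma_+=0$ for $s<t$, it follows that
\[
\|\Gamma_\pm(t,s)\|_{L^2(I_0)}\lesssim|t-s|^{-1/2}\min(1,s/t).
\]
The kernel $|t-s|^{-1/2}\min(1,s/t)\,s^{-1/2}$ passes Schur's test. (Without the factor $s/t$ the test would fail logarithmically.) By \eqref{sources}, the first term of \eqref{green} is therefore $O(\delta\CN)$ in $L^2_tL^2(I_0)$.

In the same norm, the term with $d_0$ is $O(D)$, and the term with $k_\pm$ is $O(\delta\CN)$ by Young's inequality. In $\tilde z_+(T)=z_+(T)+q(T)$, the first summand contributes $O(\Theta)$. For the second, Young's inequality gives $\|q(T)\|_{L^4}\lesssim\delta T^{-1/4}\CN$. Hence
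\[
\|e^{-c|\eta|(T-t)}q(T)\|\lesssim\delta\,T^{-1/4}(T-t)^{-1/4}\CN,
\]
which is $O(\delta\CN)$ in $L^2(0,T)$. Since $\|z_\pm-\tilde z_\pm\|\lesssim S$, this completes the proof of \eqref{goal1}.

For \eqref{goal2} we use the backward formula at $t=0$. It gives
\[
\|z_+(0)\|_{L^2(I_0)}\lesssim\Theta+\|q(0)\|+\|q(T)\|+\int_0^T(1+s)^{-1/2}\bar m\,ds+\|k_+\|_{L^2_tL^2(I_0)} .
\]
The right side is $O(\Theta+\delta\CN)$ by \eqref{sources} and the Cauchy--Schwarz inequality.

{\it Step 4: conclusion.} By \eqref{slave} and \eqref{gsup}--\eqref{goal1}, $\CN\lesssim D+\Theta+\delta\CN$. So $\CN\lesssim D+\Theta$. Let $f_j=U_j(0)-Q$ and $f=f_1-f_2=\xi+\phi$. At $t=0$ we have $\|\gamma_j\|\lesssim\delta$ and $\|\gamma\|\lesssim\|f\|_0$ by Lemma \ref{L:mod}, and
\[
V_j=\tau_{-\gamma_j}f_j+(\tau_{-\gamma_j}Q-Q-\gamma_jQ').
\]
From \eqref{tau} we get $D\lesssim\|f\|_0$ and $\|V(0)-f\|_{-1}\lesssim\delta\|f\|_0$. With \eqref{goal2} this gives
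\[
\|\phi\|_X\lesssim\|\Pi^uV(0)\|_X+\delta\|f\|_0\lesssim\Theta+\delta\|\xi\|_0+\delta\|\phi\|_X .
\]
Both inequalities in \eqref{diff} follow.
\end{proof}

\begin{corollary}\label{C:adm}
Let $1\le T\le\infty$.
\begin{enumerate}
\item For two admissible $\delta$-orbits on $[0,T]$, \eqref{diff} holds with $\Theta$ replaced by $0$.
\item There is $C_1\ge1$ such that every admissible $\delta$-orbit with datum $Q+\xi+\phi$ is a $C_1\|\xi\|_X$-orbit.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Only $T=\infty$ needs an argument. Apply Proposition \ref{P:diff} to $(U_j,Q)$ on finite intervals, where $\Theta\lesssim\delta$. This shows that $W_1,W_2\in L^2(0,\infty)$, and so $W,\rho\in L^2(0,\infty)$. Choose $T_n\to\infty$ with $T_n^{1/2}W(T_n)\to0$. By \eqref{zW}, the part of $\Theta(T_n)$ that comes from $I_0\cup I_m$ tends to zero. On $I_*\cap\{|\eta|<\eta_*\}$, \eqref{zeq} and \eqref{fatou}, which holds equally for differences, give
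\begin{equation}\label{future}
|z_+(t)|\lesssim\int_t^\infty e^{-c\kappa(s-t)}\rho(s)\,ds .
\end{equation}
By Lemma \ref{L:edge} the $L^2$ norm of the right side is $O(\|\rho\|_{L^2(t,\infty)})$. Thus $\Theta(T_n)\to0$, and we pass to the limit in \eqref{diff}.

(2) Part (1) with $U_2=Q$ gives $\|\phi\|_X+\sup_t(\|v\|_0+\|\gamma_y\|)\lesssim\|\xi\|_X$. In particular $|\CS(U)|\lesssim\|\xi\|_X^2$. The functional $s(u)=\int\frac12u_x^2+\frac12u^2-\frac13u^3\,dx$ is translation invariant and $s'(Q)=0$. Hence
\[
\CS(U)=\tfrac12\|U_y\|^2+\int\big(s(U(\cdot,y))-s(Q)\big)dy=\tfrac12\big(\|U_y\|^2+\|v_x\|^2+\|v\|^2\big)-\int_{\R^2}\big(Qv^2+\tfrac13v^3\big) .
\]
We have $\|v_y\|\le\|U_y\|+C\|\gamma_y\|$, $\int Qv^2\lesssim\|v\|_0^2$ and $\int|v|^3\lesssim\delta\|v\|_{H^1}^2$. It follows that $\|v\|_{H^1}\lesssim\|\xi\|_X$, and so $d(U)\lesssim\|\xi\|_X$.
\end{proof}

\subsection{Construction of the manifold}
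We now fix $\delta$ so small that all the above holds. Put $\varepsilon=\delta/(2C_1)$, and let $X^{cs}(\varepsilon)$ be the open ball of radius $\varepsilon$ in $X^{cs}$.

\begin{theorem}\label{T:main}
For each $\xi\in X^{cs}(\varepsilon)$ there is a unique $h^{cs}(\xi)\in X^u$ such that the solution with datum $Q+\xi+h^{cs}(\xi)$ is a $\delta$-orbit on $[0,\infty)$. We have $h^{cs}(0)=0$, $\|h^{cs}(\xi)\|_X<\varepsilon$, and
\begin{equation}\label{lip}
\|h^{cs}(\xi_1)-h^{cs}(\xi_2)\|_X\le C\big(\|\xi_1\|_X+\|\xi_2\|_X\big)\|\xi_1-\xi_2\|_0 .
\end{equation}
\end{theorem}

\begin{proof}
Uniqueness follows from Corollary \ref{C:adm}(1). So do the bounds, because by Corollary \ref{C:adm}(2) we may replace $\delta$ by $C_1\max_j\|\xi_j\|_X$. It remains to prove existence.

{\it Step 1: finite time.} Fix $1\le T<\infty$. For data $Q+\xi+\phi$ with $d(U(T))$ small, put $\Phi(\xi,\phi)=\Pi^uV(T)\in X^u$. The map $(\gamma,f)\mapsto\tau_{-\gamma}f$ is $C^1$ from $\CB\times L^2_a$ to $H^{-2}_a$, and $\Pi^u$ is bounded on $H_a^{-2}$. So $\Phi$ is $C^1$ by Lemmas \ref{L:mod} and \ref{L:cauchy}.

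Suppose that $(\xi,\phi)$, with $\xi\in X^{cs}(\varepsilon)$, generates an admissible $\delta$-orbit on $[0,T]$. By Corollary \ref{C:adm}(2) it is a $\delta/2$-orbit, so it satisfies \eqref{decay} with $\delta/2$ in place of $\delta$. By Lemmas \ref{L:mod} and \ref{L:cauchy}, all nearby data then generate $\delta$-orbits that satisfy \eqref{decay}. We apply Proposition \ref{P:diff} to $(\xi,\phi+s\phi')$ and $(\xi,\phi)$ and let $s\to0$. This gives
\begin{equation}\label{below}
\|\phi'\|_X\lesssim T^{1/2}\|D_\phi\Phi(\xi,\phi)\phi'\|_X\qquad\text{for all }\phi'\in X^u .
\end{equation}

Now fix $\xi\in X^{cs}(\varepsilon)$. Let $\Sigma$ be the set of $s\in[0,1]$ for which some $(s\xi,\phi_s)$ generates an admissible $\delta$-orbit on $[0,T]$ and $D_\phi\Phi(s\xi,\phi_s)$ is invertible. We have $0\in\Sigma$, since $D_\phi\Phi(0,0)$ is the Fourier multiplier $e^{\lambda_+T}$. The set $\Sigma$ is open, by the implicit function theorem and the previous paragraph. It is also closed. Indeed, $\phi_s$ is Lipschitz in $s$ by Corollary \ref{C:adm}(1), admissible $\delta/2$-orbits are preserved under limits of the data, and the inverses of $D_\phi\Phi$ are uniformly bounded by \eqref{below}. Hence $1\in\Sigma$.

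{\it Step 2: infinite time.} Let $U^n$ be the admissible orbit on $[0,n]$ obtained in Step 1, and let $\gamma^n$ be its phase. It is a $C_1\|\xi\|_X$-orbit. By Lemma \ref{L:bound}, $\|\gamma^n(t)\|\lesssim\delta(1+t)$. So on each bounded time interval $U^n-Q$ is bounded in $X$, and $\p_tU^n$ is bounded in $H^{-2}$. A subsequence converges in $C_{loc}([0,\infty);L^2_{loc})$, and weakly in $Q+X$ at each time. The limit $U$ is a weak solution with datum in $Q+\xi+X^u$. By Lemma \ref{L:cauchy}(1) it is the solution with this datum. For fixed $t$, a subsequence of $\gamma^n(t)$ converges weakly in $H^1(\R)$ and locally uniformly. Weak lower semicontinuity then gives $d(U(t))\le C\|\xi\|_X$. The same argument, applied to nearly optimal phases in the definition of $d(U^n(t))$, gives $d(U(t))\le\liminf_nd(U^n(t))\le\delta/2$. These phases are bounded in $H^1(\R)$, as they lie within $O(\delta)$ of $\gamma^n(t)$ by the proof of Lemma \ref{L:mod}. Likewise $\|U(0)-Q\|_X\le\delta/2$. Thus $U$ is a $\delta$-orbit on $[0,\infty)$.
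\end{proof}

The center-stable manifold is the graph
\[
\CW^{cs}=\{Q+\xi+h^{cs}(\xi):\xi\in X^{cs}(\varepsilon)\}.
\]

\section{Local dynamics near the line soliton}\label{S:dyn}

\subsection{Dynamics off the center-stable manifold}
Let $\mathcal O$ be the set of all $Q+\xi+\phi$ with $\|\xi\|_X<\varepsilon$ and $\|\phi\|_X<\varepsilon$.

\begin{proposition}\label{P:char}
Let $U(0)=Q+\xi+\phi\in\mathcal O$. If $U(0)\in\CW^{cs}$, then $d(U(t))\le C_1\|\xi\|_X$ for all $t\ge0$. Otherwise $d(U(t))>\delta$ for some $t>0$.
\end{proposition}

\begin{proof}
The first statement is Corollary \ref{C:adm}(2). Since $\|U(0)-Q\|_X<2\varepsilon\le\delta$, the second is the uniqueness in Theorem \ref{T:main}.
\end{proof}

In particular the data that leave form an open dense subset of $\mathcal O$. The manifold is also locally invariant: if $U(0)\in\CW^{cs}$, $t\ge0$ and $U(t)\in\mathcal O$, then $U(t)\in\CW^{cs}$.

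\subsection{Asymptotic stability on the center-stable manifold}

\begin{proposition}\label{P:asym}
Let $U(0)=Q+\xi+h^{cs}(\xi)\in\CW^{cs}$. Write $U=\tau_\gamma(Q+v)$ and $v=A\psi+w$ as above. Then
\[
\|w(t)\|_0+\|\nabla\gamma(t)\|\lesssim\|\xi\|_X(1+t)^{-1/2},\qquad\|A(t)\|_{L^4}\lesssim\|\xi\|_X(1+t)^{-1/4},
\]
and $\|v(t)\|_1+\|\gamma(t)\|_{L^\infty}\to0$ as $t\to+\infty$. In particular
\[
\lim_{t\to+\infty}\ \sup_{y_0\in\R}\|e^{ax}(U(t)-Q)\|_{H^1(\R\times(y_0,y_0+1))}=0 .
\]
\end{proposition}

\begin{proof}
We work with the pair $(U,Q)$. The rates follow from Proposition \ref{P:decay}, with $C_1\|\xi\|_X$ in place of $\delta$, and the Hausdorff--Young inequality. By Corollary \ref{C:adm}(1), $W$ and $t^{-1/4}B$ belong to $L^2(0,\infty)$. So do $\rho$ and $\omega$.

By \eqref{zeq}, \eqref{future} and \eqref{Ahat},
\[
|\hat A(t)|\lesssim e^{-c\kappa t}d_0+\int_0^\infty e^{-c\kappa|t-s|}\rho(s)\,ds .
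\]
The right side tends to zero in $L^2(I_*)$. This holds by dominated convergence if $\rho$ has compact support, and in general by density and Lemma \ref{L:edge}. Hence $\|v(t)\|_0\to0$. Since $\|Qv\|_1^2\lesssim\|v\|_0\|v\|_2$, \eqref{H1a} then gives $\|v(t)\|_1\to0$.

It remains to treat the phase. Lemma \ref{L:proj}(1) gives $|\hat\gamma|\lesssim|\eta|^{-1}|z_+-z_-|+\|\hat w\|_{L^2_a}$ on $I_0$, and $z_+-z_-=\tilde z_+-\tilde z_-$. By \eqref{fatou}, formula \eqref{green} holds with $T=\infty$ and without the terminal term. We use \eqref{cancel}, together with $\min(1,|\eta|s)\le(|\eta|s)^{1/2}$ and $|m|\lesssim\omega^2$, to get
\[
\frac{|z_+-z_-|}{|\eta|}\lesssim e^{-c|\eta|t}d_0+\int_0^\infty e^{-c|\eta||t-s|}\big(|\eta|^{-1/2}s^{1/2}\omega^2+\rho+|q|\big)ds .
\]
Integrating over $I_0$, and writing $n(s)=s^{1/2}\omega^2+B^2$, we find
\[
\|\gamma(t)\|_{L^\infty}\lesssim\delta t^{-1/2}+\int_0^\infty\frac{\rho(s)}{1+|t-s|}\,ds+\int_0^\infty\frac{n(s)}{|t-s|^{1/2}}\,ds .
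\]
The first integral is a convolution of two $L^2$ functions, so it tends to zero. For the second, note that $n\lesssim s^{-1/2}$ and $s^{-1/2}n\in L^1(0,\infty)$. Let $0<\nu<\frac12$. The region $|s-t|\le\nu t$ contributes $O(\nu^{1/2})$. Outside it, $s^{1/2}|t-s|^{-1/2}$ is bounded and tends to zero pointwise as $t\to\infty$. So this part tends to zero by dominated convergence. Since $\nu$ is arbitrary, $\|\gamma(t)\|_{L^\infty}\to0$.
\end{proof}

\begin{corollary}\label{C:homo}
Let $f\in X$ be small and even in $x$, and let $\xi=f-\Pi^uf$. The solution with datum $Q+\xi+h^{cs}(\xi)$ satisfies $d(U(t))\lesssim\|f\|_X$ for all $t\in\R$, and it converges to $Q$ in $H^1_{loc}(\R^2)$ as $t\to\pm\infty$. It differs from $Q$ unless $f\in X^u$.
\end{corollary}

\begin{proof}
Elements of $X^u$ are even in $x$, so $U(0)$ is even in $x$. By the symmetry of \eqref{zktr}, $U(-t,-x,y)=U(t,x,y)$. Now apply Propositions \ref{P:char} and \ref{P:asym}.
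\end{proof}

\begin{remark}\label{R:weight}
The linear analogue of Proposition \ref{P:char} fails if the data are measured in $H^1$ alone. Suppose that $\|e^{t\CL}\xi\|\le C\|\xi\|_{H^1}$ for all $\xi\in X^{cs}$ and $t\ge0$. Concentrating $\hat\xi$ at frequencies $|\eta|\downarrow\eta_*$, we get $\|e^{t\CL_{\mu_*}}f\|\lesssim\|f\|_{H^1}$ for $f\in C_c^\infty(\R)$. As $t\to\infty$, $e^{t\CL_{\mu_*}}f$ converges in $L^2_a$ to $\la f,\zeta_*\ra\psi/\la\psi,\zeta_*\ra$. Thus $|\la f,\zeta_*\ra|\lesssim\|f\|_{H^1}$. This is false, because $\zeta_*$ has a nonzero limit at $+\infty$.
\end{remark}

\end{document}
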